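# The abelian Yang–Mills–Higgs functional at every coupling: Γ-convergence to area, branched transport and size

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Γ-limit of the abelian Yang–Mills–Higgs energy on a line bundle over a closed manifold of dimension $n\ge3$ is known in the London scaling and in the self-dual scaling. In both it is the codimension-two area. We determine the Γ-limit for every behaviour of the Ginzburg–Landau parameter $\kappa$. It is the area when $\kappa\to\infty$, a multiplicity-dependent mass when $\kappa$ has a finite positive limit, and the size when $\kappa\to0$. For every $\kappa<1/\sqrt2$ we also prove that the radial planar vortex of any degree is a global minimiser, and that its energy is strictly subadditive in the degree. In this range the limit is a branched transport energy, and minimisers need not concentrate on area-minimising cycles.

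## 1. Introduction

### Setting

Let $M$ be a closed, connected, oriented Riemannian manifold of dimension $n\ge3$, and put $m=n-2$. Let $L\to M$ be a Hermitian line bundle with a smooth metric connection $D_0$, whose real curvature form is $F_0$. For a section $u$ and a real 1-form $A$, both of class $W^{1,2}$, put $D_A=D_0-iA$, $F_A=F_0+dA$, and

$$
e_{\varepsilon,\lambda}(u,A)=\frac12|D_Au|^2+\frac{\lambda^2}{2}|F_A|^2+\frac{(1-|u|^2)^2}{4\varepsilon^2},\qquad
G_{\varepsilon,\lambda}=\int_Me_{\varepsilon,\lambda}.
$$

The Ginzburg–Landau parameter is $\lambda/\varepsilon$. The gauge-invariant Jacobian $J$ and its dual $m$-cycle $T$ are defined by

$$
j(u,A)=\langle D_Au,iu\rangle,\qquad J(u,A)=\tfrac12\big(dj(u,A)+F_A\big),\qquad
T(u,A)(\omega)=\frac1\pi\int_MJ(u,A)\wedge\omega .
$$

We write $\mathbb M$ for the mass and $\mathbb F(T)=\sup\{T(\omega):\|\omega\|_\infty,\|d\omega\|_\infty\le1\}$ for the flat norm. Let $\mathcal C$ be the set of integral $m$-cycles whose class in $H_m(M;\mathbb Z)$ is Poincaré dual to $c_1(L)$.

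### Previous results

- Canevari, Dipasquale and Orlandi [CDO] treated $\lambda=1$. They proved that $G_{\varepsilon,1}/|\log\varepsilon|$ Γ-converges to $\pi\mathbb M$ on $\mathcal C$, with compactness of Jacobians in $W^{-1,p}$ for $p<n/(n-1)$. Their proof builds on the non-magnetic results [JS, ABO].
- Parise, Pigati and Stern [PPS] treated the self-dual coupling $\lambda/\varepsilon=1/\sqrt2$. There $G_{\varepsilon,\lambda}$ itself Γ-converges to $\pi\mathbb M$ on $\mathcal C$.

To my knowledge, these are the only scalings treated so far in this setting. A branched transport limit was derived in [CGOS] for a different problem, a three-dimensional type I slab in an applied field.

In the plane, radial vortices of every degree exist [BC] and are unique [Mu]. Gustafson and Sigal [GS] proved that they are linearly stable for $\lambda/\varepsilon<1/\sqrt2$, as conjectured by Jaffe and Taubes [JT]. I know of no earlier proof of their global minimality in this range.

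### New results

Let $E_\kappa$ be the integral of $e_{1/\kappa,1}$ over $\mathbb R^2$, with $D_0=d$. A dilation turns the planar integral of $e_{\varepsilon,\lambda}$ into $E_{\lambda/\varepsilon}$. Let $(r,\vartheta)$ be polar coordinates. For $N\in\mathbb Z$, let $\mathcal V_N$ be the set of smooth planar pairs equal to $(e^{iN\vartheta},N\,d\vartheta)$ outside a compact set.

Throughout the paper,

$$
\varepsilon_k\to0,\qquad 0<\lambda_k\le1,\qquad \kappa_k:=\lambda_k/\varepsilon_k\to\kappa\in[0,\infty].
$$

No condition is placed on the rates. Define the energy scale $\Lambda_k$ and the tension $\psi_\kappa$ as follows.

| Regime | $\Lambda_k$ | $\psi_\kappa(N)$ |
|---|---|---|
| $\kappa=\infty$ | $\log\kappa_k$ | $\pi\lvert N\rvert$ |
| $0<\kappa<\infty$ | $1$ | $\inf_{\mathcal V_N}E_\kappa$ |
| $\kappa=0$ | $1/\lvert\log\kappa_k\rvert$ | $\pi$ if $N\ne0$, and $0$ if $N=0$ |

Put $e_k=e_{\varepsilon_k,\lambda_k}$ and $\mathcal G_k=G_{\varepsilon_k,\lambda_k}/\Lambda_k$. For an integral current $S$ carried by a rectifiable set $\Sigma$ with multiplicity $\theta\ge1$, put

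$$
\mathbb M_\kappa(S)=\int_\Sigma\psi_\kappa(\theta)\,d\mathcal H^m .
$$

Given pairs $(u_k,A_k)$, write $T_k=T(u_k,A_k)$ and $\mu_k=\Lambda_k^{-1}e_k(u_k,A_k)\,\mathrm{vol}$.

**Theorem A.**

(i) *Let $\kappa>0$ and $\sup_k\mathcal G_k(u_k,A_k)<\infty$. Then a subsequence of $T_k$ converges to a cycle of finite mass, in the flat norm and in $W^{-1,p}$ for all $1\le p<n/(n-1)$.*

(ii) *Let $\kappa\in[0,\infty]$ and $\sup_k\mathcal G_k(u_k,A_k)<\infty$. Suppose $\mathbb F(T_k-S)\to0$, where $\mathbb M(S)<\infty$. Then $S\in\mathcal C$, and every weak limit point $\mu$ of $\mu_k$ satisfies $\mu\ge\psi_\kappa(\theta)\mathcal H^m\llcorner\Sigma$. In particular, $\liminf_k\mathcal G_k(u_k,A_k)\ge\mathbb M_\kappa(S)$.*

(iii) *Let $\kappa\in[0,\infty]$. For every $S\in\mathcal C$ there are smooth pairs with $\mathbb F(T_k-S)\to0$ and $\mathcal G_k(u_k,A_k)\to\mathbb M_\kappa(S)$.*

The case $\lambda_k\equiv1$ is the main theorem of [CDO]. The case $\kappa_k\equiv1/\sqrt2$ is the Γ-convergence theorem of [PPS]. Among the new cases, $\lambda=\varepsilon^a$ with $0<a<1$ gives $G_{\varepsilon,\lambda}/|\log\varepsilon|\to(1-a)\pi\mathbb M$.

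The range $\lambda>1$ reduces to [CDO]. Indeed, take $F_0$ harmonic. Then $G_{\varepsilon,\lambda}-\frac{\lambda^2}2\|F_0\|_2^2$ is nondecreasing in $\lambda$. It is independent of $\lambda$ on the recovery sequences of [CDO], which have $A=0$.

The second theorem identifies the tension in the whole type I range.

**Theorem B.** *Let $0<\kappa<1/\sqrt2$ and $N\ge1$. The infimum of $E_\kappa$ over all smooth pairs with $|u|\to1$ and degree $N$ at infinity equals $\psi_\kappa(N)$, and it is the energy of a radial vortex*

$$
u=f(r)e^{iN\vartheta},\qquad A=(N-q(r))\,d\vartheta .
$$

*Moreover, $\psi_\kappa(N)/N$ is strictly decreasing in $N$. In particular $\psi_\kappa(N+N')<\psi_\kappa(N)+\psi_\kappa(N')$ for $N,N'\ge1$.*

**Corollary C.** *Let $\kappa>0$ and $\mathcal G_k(u_k,A_k)\le\inf\mathcal G_k+o(1)$. Then $\inf\mathcal G_k\to\min_{\mathcal C}\mathbb M_\kappa$. Along a subsequence, $T_k$ converges to a minimiser $S$ of $\mathbb M_\kappa$ in $\mathcal C$, and $\mu_k\rightharpoonup\psi_\kappa(\theta)\mathcal H^m\llcorner\Sigma$. For every $0<\kappa<1/\sqrt2$ there is a line bundle over the flat 3-torus for which no such $S$ minimises mass in $\mathcal C$.*

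Two limitations should be noted. For $1/\sqrt2<\kappa<\infty$ one expects $\psi_\kappa(N)=|N|\psi_\kappa(1)$; this planar statement is neither proved nor used here. For $\kappa=0$ compactness is false, and we make no claim about minimisers. To see the failure, apply (iii) diagonally to $S+l\,\partial Q$ as $l\to\infty$, with $Q$ a fixed embedded $(m+1)$-simplex.

The slicing method follows [JS]. Singular unit sections are used as in [ABO, PPS, CDO]. The planar tension as $\kappa\to0$ was predicted by Yung [Y].

## 2. Preliminaries

Constants $C$ do not depend on $k$. Since $\kappa_k\le1/\varepsilon_k$, we have $\varepsilon_k^\alpha\Lambda_k\to0$ for every $\alpha>0$.

For pairs of finite energy [CDO, §1],

$$
J(X,Y)=\langle iD_{A,X}u,D_{A,Y}u\rangle+\tfrac12(1-|u|^2)F_A(X,Y).
$$

Hence, for orthonormal $X,Y$,

$$
|J(X,Y)|\le\max\Big\{1,\frac{\varepsilon}{\sqrt2\lambda}\Big\}\,e_{\varepsilon,\lambda}.\tag{2.1}
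$$

**Norms.** Let $\|\cdot\|_\alpha$ be the norm dual to $C^{0,\alpha}$, where $0<\alpha<1$. Every cycle $T$ of finite mass satisfies

$$
C^{-1}\mathbb F(T)\le\|T\|_\alpha\le C\,\mathbb F(T)^\alpha\,\mathbb M(T)^{1-\alpha}.\tag{2.2}
$$

For the first inequality, use $L^q$ Hodge theory [Sc] with $q$ large. Any smooth $\omega$ differs by an exact form from some $\omega'$ with $\|\omega'\|_{W^{1,q}}\le C(\|\omega\|_\infty+\|d\omega\|_\infty)$. For the second, mollify the test form at scale $\mathbb F(T)/\mathbb M(T)$. By Morrey's embedding, convergence in all the norms $\|\cdot\|_\alpha$ implies convergence in $W^{-1,p}$ for $p<n/(n-1)$.

**Truncation and smoothing.** Replacing $u$ by $u/\max(1,|u|)$ does not increase $e_{\varepsilon,\lambda}$ pointwise. It changes $j$ by at most $\big||u|^2-1\big|\,|D_Au|\le C\varepsilon e_{\varepsilon,\lambda}$. So it changes $T$ by at most $C\varepsilon G_{\varepsilon,\lambda}$ in flat norm.

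Suppose $u\in W^{1,2}$, $|u|\le1$ and $A,dA\in L^2$. Mollification in unitary trivialisations, with a partition of unity, gives smooth pairs with $|u_i|\le1$, $u_i\to u$ in $W^{1,2}$, and $(A_i,dA_i)\to(A,dA)$ in $L^2$. Their energy densities and Jacobians converge in $L^1$. A planar pair that is smooth near infinity can be left unchanged there.

By these remarks and (2.1)–(2.2), in proving (i) and (ii) we may assume that the pairs are smooth and $|u_k|\le1$. We may also impose $|u|\le1$ in the definition of $\psi_\kappa$.

**Normalised sections.** If $|u|\le1$, put $\tilde u=u/\max(\frac12,|u|)$. Then $|D_A\tilde u|\le2|D_Au|$, and $J(\tilde u,A)=0$ almost everywhere on $\{|u|\ge\frac12\}$. Treating this set and its complement separately gives

$$
|j(\tilde u,A)-j(u,A)|+|D_A\tilde u-i\,j(u,A)\tilde u|\le C(1-|u|^2)|D_Au|\le C\varepsilon e_{\varepsilon,\lambda}.\tag{2.3}
$$

## 3. Planar estimates

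Each $\psi_\kappa$ is even and subadditive, with $\psi_\kappa(0)=0$. For subadditivity when $0<\kappa<\infty$, translate two competitors far apart, take $(u_1u_2,A_1+A_2)$, and change gauge. Since $\int J=\pi N$ on $\mathcal V_N$, for $0<\kappa\le\kappa'<\infty$ we also have

$$
\pi\min(1,\sqrt2\kappa)|N|\le\psi_\kappa(N)\le\psi_{\kappa'}(N)\le(\kappa'/\kappa)^2\psi_\kappa(N).\tag{3.1}
$$

We use the following case of the vortex ball construction [SS, Theorem 4.1].

**Ball construction.** *There are absolute constants $\kappa_0,C$ with the following property. Let $\kappa\ge\kappa_0$ and $0<\gamma\le1/8$. Let a smooth pair on an open set $\Omega\subset\mathbb R^2$ have $E:=\int_\Omega e_{1/\kappa,1}\le\kappa^{1/4}$. Put $\Omega'=\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)>1/\kappa\}$. Then $\Omega'\cap\{|u|\le\frac12\}$ is covered by finitely many disjoint closed discs of total radius $\kappa^{-\gamma}$. If $N_i$ are the degrees of $u$ around the discs contained in $\Omega'$ and $N_*=\sum|N_i|\neq0$, then*

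$$
N_*\le\frac{CE}{\log\kappa},\qquad E\ge\pi N_*\Big(\log\frac{\kappa^{1-\gamma}}{N_*}-C\Big).
$$

**Lemma 1.** *For $N\ne0$,*

$$
\liminf_{\kappa\to\infty}\frac{\psi_\kappa(N)}{\log\kappa}\ge\pi|N|,\qquad\liminf_{\kappa\to0}|\log\kappa|\,\psi_\kappa(N)\ge\pi .
$$

*Proof.* Let $(u,A)\in\mathcal V_N$ have energy $E$ and $|u|\le1$.

For the first claim we may assume $E\le4|N|\log\kappa$. The ball construction on a large disc gives $|N|\le N_*\le C|N|$. So $E\ge\pi|N|(1-\gamma)\log\kappa-C_N$, and $\gamma$ is arbitrarily small.

For the second we may assume $E\le4/|\log\kappa|$. Fix $\delta\in(0,\frac12)$, and let $a_1,a_2$ be the areas of $\{|u|<\delta\}$ and $\{|u|<1-\delta\}$. The Jacobian of $(u/\max(\delta,|u|),A)$ has integral $\pi N$ and vanishes almost everywhere outside $\{|u|<\delta\}$. Therefore

$$
\pi\le E/\delta^2+\sqrt{Ea_1}.
$$

For small $\kappa$ this gives $a_1\ge1$. The potential term gives $a_2\le4E/(\kappa\delta)^2\le\kappa^{-2}$. By the Pólya–Szegő inequality and the formula for the capacity of an annulus,

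$$
E\ge\frac12\int|\nabla|u||^2\ge\frac{2\pi(1-2\delta)^2}{\log(a_2/a_1)}\ge\frac{\pi(1-2\delta)^2}{|\log\kappa|}.\qquad\blacksquare
$$

**Lemma 2.** *There are absolute constants $c,C>0$ with the following property. Let $(u,A)$ be smooth on a closed disc $B$ of radius $r\ge\max(\varepsilon,\lambda)$, and suppose $\beta:=\int_{\partial B}e_{\varepsilon,\lambda}\le c/\varepsilon$. Then $u\neq0$ on $\partial B$, and its degree $N$ there satisfies*

$$
\Big|\int_BJ-\pi N\Big|\le C\varepsilon\beta,\qquad
\psi_{\lambda/\varepsilon}(N)\le\int_Be_{\varepsilon,\lambda}+C(\varepsilon+\lambda)\beta .
$$

*Proof.* Centre $B$ at the origin and put $g=1-|u|$ on $\partial B$. Then

$$
\sup g^2\le\frac1{2\pi r}\int_{\partial B}g^2+2\int_{\partial B}|g||g'|\le C\varepsilon\beta\le\frac14
$$

if $c$ is small. On $\partial B$ write $u=(1-g)e^{i\varphi(\vartheta)}$ and, tangentially, $d\varphi-A=h(\vartheta)\,d\vartheta$. Then $\int_{\partial B}(h/r)^2\le8\beta$. Stokes' theorem gives

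$$
2\int_BJ=2\pi N-\int_0^{2\pi}(1-|u|^2)h\,d\vartheta,
$$

and the first estimate follows by Cauchy–Schwarz.

For $t=|x|-r>0$, extend the pair by

$$
u=\big(1-(1-t/\varepsilon)_+\,g(\vartheta)\big)e^{i\varphi(\vartheta)},\qquad
A=d\varphi-(1-t/\lambda)_+\,h(\vartheta)\,d\vartheta .
$$

The tangential part of $A$ is continuous across $\partial B$, so $dA$ is bounded. Outside $B$, the modulus gradient and the potential cost at most $C\varepsilon\beta$. The terms $|u|^2|d\varphi-A|^2$ and $\lambda^2|dA|^2$ cost at most $C\lambda\beta$. After truncation, smoothing and a change of gauge, the pair lies in $\mathcal V_N$. ∎

A smooth pair of finite energy on $\mathbb R^2$ has large circles on which $\beta\to0$. Hence

$$
E_\kappa(u,A)\ge\psi_\kappa(N)\quad\text{if }|u|\to1\text{ and }u\text{ has degree }N\text{ at infinity}.\tag{3.2}
$$

With (3.1) and the self-dual vortices of [JT], this gives $\psi_{1/\sqrt2}(N)=\pi|N|$.

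**Lemma 3.** *Let $\kappa\in[0,\infty]$. Let $(u_k,A_k)$ be smooth on a bounded open set $\Omega\subset\mathbb R^2$, with Jacobians $J_k$ and $E:=\liminf\Lambda_k^{-1}\int_\Omega e_k<\infty$. Let $\nu$ be a finite signed measure such that $\pi^{-1}J_k\to\nu$ uniformly on 1-Lipschitz test functions with compact support in $\Omega$. Then $\nu$ is a finite sum $\sum N_i\delta_{x_i}$ over distinct points, with $N_i\in\mathbb Z$ and $\sum\psi_\kappa(N_i)\le E$.*

*Proof.* Pass to a subsequence realising $E$ along which $\Lambda_k^{-1}e_k\,dx\rightharpoonup\mu$. Fix $B_{r_0}(x)\Subset\Omega$ and put

$$
g_k(r)=\pi^{-1}\int_{B_r(x)}J_k-\nu(B_r(x)).
$$

Testing with $z\mapsto\int_{\min(|z-x|,r_0)}^{r_0}\operatorname{sign}g_k(r)\,dr$ shows that $g_k\to0$ in $L^1(0,r_0)$. By Fatou's lemma, for almost every $r$ there is a subsequence with $g_k(r)\to0$ and $\int_{\partial B_r}e_k\le C_r\Lambda_k$.

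Put $\lambda_k'=\lambda_k$ if $\kappa<\infty$, and $\lambda'_k=\lambda_k/\Lambda_k$ if $\kappa=\infty$. Then $\lambda_k'\to0$, and $e_{\varepsilon_k,\lambda_k'}\le e_k$ for large $k$. Lemma 1 and (3.1) give

$$
\liminf_k\Lambda_k^{-1}\psi_{\lambda_k'/\varepsilon_k}(N)\ge\psi_\kappa(N)\qquad(N\in\mathbb Z).
$$

Apply Lemma 2 with parameters $(\varepsilon_k,\lambda_k')$. The degrees on $\partial B_r$ converge to $\nu(B_r(x))$, so they eventually equal it. Thus, for almost every $r$,

$$
\nu(B_r(x))\in\mathbb Z,\qquad\psi_\kappa\big(\nu(B_r(x))\big)\le\mu(\overline B_r(x)).
$$

As $r\to0$, $\nu(B_r(x))\to\nu(\{x\})$. So $\nu(B_r(x))=\nu(\{x\})\in\mathbb Z$ for almost every small $r$, and $\psi_\kappa(\nu(\{x\}))\le\mu(\{x\})$.

Since $\inf_{N\ne0}\psi_\kappa(N)>0$, there are finitely many atoms. At every other point $\nu(B_r(x))=0$ for almost every small $r$. Differentiating $\nu$ with respect to $|\nu|$ shows that $\nu$ has no non-atomic part. ∎

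## 4. Compactness: proof of Theorem A(i)

By (2.1), $\mathbb M(T_k)\le C\Lambda_k$. We show that, for every $\alpha\in(0,1)$,

$$
|T_k(\omega)|\le C\|\omega\|_\infty+o(1)\|\omega\|_{C^{0,\alpha}}.\tag{4.1}
$$

For $\kappa<\infty$ this is the mass bound. Let $\kappa=\infty$ and put $h_k=\kappa_k^{-1/(10m)}$. We first prove

$$
|T_k(\omega)|\le C\|\omega\|_\infty+Ch_k\|\omega\|_{C^1}.\tag{4.2}
$$

By a partition of unity it suffices to estimate $\int g(y)\,dy$, where

$$
g(y)=\int_\Omega J_{12}(x,y)\,\phi(x,y)\,dx .
$$

Here $\Omega\times Y\subset\mathbb R^2\times\mathbb R^m$ is a coordinate box over which $L$ is trivialised, $J=J(u_k,A_k)$, and $\phi$ is supported in a fixed compact subset of the box. Let $E(y)$ be the Euclidean planar energy of the restriction to $\Omega\times\{y\}$. Then $\int E(y)\,dy\le C\Lambda_k$.

Suppose $E(y)\le\kappa_k^{1/4}$. Apply the ball construction with $\gamma=1/8$, in units of $\lambda_k$. For large $k$, the discs meeting the support of $\phi$ stay away from $\partial\Omega$. On that support, $J(\tilde u_k,A_k)$ vanishes outside the discs. It has integral $\pi N_i$ on each of them, and it is bounded by $Ce_k$. Replace $\phi$ on each disc by its value at the centre, and use (2.3) with $\varepsilon_k\le1/\kappa_k$. This gives

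$$
|g(y)|\le CE(y)\big(\Lambda_k^{-1}\|\phi\|_\infty+\kappa_k^{-1/8}\|\nabla\phi\|_\infty\big).
$$

The set $Y_*$ of the remaining $y$ has measure at most $C\Lambda_k\kappa_k^{-1/4}$. Since $dJ=0$, for $a\geq3$ we have

$$
\partial_ag=\int_\Omega(J_{12}\partial_a\phi+J_{2a}\partial_1\phi+J_{a1}\partial_2\phi)\,dx .
$$

So $\|\nabla g\|_{L^1}\le C\Lambda_k\|\nabla\phi\|_\infty$. The Sobolev inequality in $\mathbb R^m$, including the case $m=1$, gives

$$
\int_{Y_*}|g|\le C|Y_*|^{1/m}\|\nabla g\|_{L^1}\le Ch_k\|\nabla\phi\|_\infty .
$$

This proves (4.2). Now mollify $\omega$ at scale $h_k$. Apply (4.2) to the mollified form and the mass bound to the remainder. We obtain (4.1) with $o(1)=C\Lambda_kh_k^\alpha$.

By (4.1) and a diagonal argument, a subsequence of $T_k$ converges weakly to a cycle $S$ of finite mass. The unit ball of $C^{0,\alpha}$ is totally bounded in $C^0$, so (4.1) also gives $\|T_k-S\|_\alpha\to0$. Flat convergence follows from (2.2). ∎

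## 5. Polyhedral cycles

Call a cycle *polyhedral* if it is an integer combination of $m$-simplices of a smooth triangulation of $M$. We use the following result from [PPS, Proposition 4.2], in the form stated in [CDO, §2.3].

**Singular sections.** *Let $P\in\mathcal C$ be polyhedral, and let $K$ be the $m$-skeleton of its triangulation. There is a section $w\in W^{1,1}(M,L)$, locally Lipschitz off $K$, with*

$$
|w|=1,\qquad|D_0w|\le C_0/\operatorname{dist}(\cdot,K),\qquad T(w,0)=P.\tag{5.1}
$$

For unit sections, $T(w,0)$ does not depend on the reference connection.

**Lemma 4.** *For every integral $m$-cycle $S$ there are polyhedral cycles $P_i$, homologous to $S$, with $\mathbb F(P_i-S)\to0$ and $\limsup\mathbb M_\kappa(P_i)\le\mathbb M_\kappa(S)$.*

*Proof.* Let $\tau:X\to M$ be a smooth triangulation, with $X$ a compact polyhedron in a Euclidean space. The map $\tau$ is bi-Lipschitz. Let $\varrho:U\to X$ be a piecewise linear retraction of a regular neighbourhood of $X$. Put $\Phi=\tau\circ\varrho$ and $S'=(\tau^{-1})_\#S$. Let $\Sigma'$ and $\theta'$ be the carrier and multiplicity of $S'$.

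Federer's approximation theorem [F, 4.2.20] gives $C^1$ diffeomorphisms $f_i$ and integral polyhedral chains $Q_i$, supported in shrinking neighbourhoods of $X$, such that

$$
f_i\to\mathrm{id}\text{ uniformly},\qquad\operatorname{Lip}f_i\to1,\qquad\mathbb M(Q_i-f_{i\#}S')+\mathbb M(\partial Q_i)\to0 .
$$

The current $Q_i-f_{i\#}S'$ has polyhedral boundary $\partial Q_i$. The deformation theorem [F, 4.2.9], on a fine grid, gives an integral polyhedral chain in $U$ with that boundary and with mass tending to zero. Subtracting it, we may assume $\partial Q_i=0$.

Put $P_i=\Phi_\#Q_i$. This cycle is carried by a subdivision of the triangulation. The cycles $P_i-(\Phi f_i)_\#S'$ have mass tending to zero, so they are eventually boundaries [F, 4.4.2]. By the homotopy formula, $(\Phi f_i)_\#S'$ is homologous to $S$ and converges to it in flat norm.

The functional $\mathbb M_\kappa$ is subadditive and at most $\psi_\kappa(1)\mathbb M$. The area formula therefore gives

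$$
\mathbb M_\kappa(P_i)\le\int_{\Sigma'}\psi_\kappa(\theta')\operatorname{Jac}^{\Sigma'}(\Phi f_i)\,d\mathcal H^m+o(1).
$$

With $\Phi$ in place of $\Phi f_i$, the integral equals $\mathbb M_\kappa(S)$. By dominated convergence, it suffices to show that the tangential differentials converge almost everywhere along a subsequence.

On a compact piece of a $C^1$ $m$-submanifold, the tangential differentials of $f_i$ converge weakly in $L^2$ to that of the identity. Their Hilbert–Schmidt norms are at most $\sqrt m\operatorname{Lip}f_i$, so the convergence is strong. Hence $D^{\Sigma'}f_i\to D^{\Sigma'}\mathrm{id}$ almost everywhere along a subsequence.

Cover $U$ by finitely many closed simplices $\Delta$, on each of which $\Phi$ agrees with a smooth map $\Phi_\Delta$. By locality of approximate differentials, for almost every $z\in\Sigma'$:

- $D^{\Sigma'}(\Phi f_i)(z)=D\Phi_\Delta(f_i(z))\,D^{\Sigma'}f_i(z)$ whenever $f_i(z)\in\Delta$;
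- $D^{\Sigma'}\Phi(z)=D^{\Sigma'}\Phi_\Delta(z)$ whenever $z\in\Delta$.

For large $i$, $f_i(z)\in\Delta$ implies $z\in\Delta$. The convergence follows. ∎

## 6. The lower bound: proof of Theorem A(ii)

Pass to a subsequence with $\mu_k\rightharpoonup\mu$ and $\sum_k\mathbb F(T_k-S)<\infty$.

### Integrality and the energy inequality

Work in a chart over which $L$ is trivial. Let $V$ be open and relatively compact in the chart, and let $\chi$ be a cutoff equal to 1 on $V$. Let $p:\mathbb R^n\to\mathbb R^m$ be a coordinate projection. The slicing inequality [F, 4.3.1–4.3.2] gives

$$
\int\mathbb F\big(\langle\chi(T_k-S),p,y\rangle\big)\,dy\le C\,\mathbb F(T_k-S).
$$

So the slices converge in flat norm for almost every $y$. Up to orientation, the slice of $T_k$ is $\pi^{-1}$ times the Jacobian of the pair restricted to $p^{-1}(y)$.

By Fatou's lemma and Lemma 3, almost every slice of $S$ in $V$ is a finite sum of Dirac masses with integer weights. Moreover,

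$$
\int\mathbb M_\kappa\big(\langle S,p,y\rangle\llcorner V\big)\,dy\le C_V\,\mu(\overline V).\tag{6.1}
$$

Here $C_V$ compares the Euclidean and Riemannian energies. It tends to 1 as the metric on $V$ tends uniformly to the Euclidean one.

White's rectifiable slices theorem [W] states that a flat chain of finite mass is rectifiable if almost all its zero-dimensional slices by coordinate projections are atomic. Apply it to cutoffs of $S$ supported in $V$. It follows that $S$ is rectifiable, with carrier $\Sigma$ and real multiplicity $\theta>0$.

The weights of the slices are $\pm\theta$. At almost every point of $\Sigma$, some coordinate projection is nondegenerate on the tangent plane. Hence $\theta$ is an integer almost everywhere, and $S$ is an integral cycle.

By the area formula, the left side of (6.1) equals $\int_{\Sigma\cap V}\psi_\kappa(\theta)\operatorname{Jac}^\Sigma p\,d\mathcal H^m$. Let $z\in\Sigma$ be a point of density one which is a Lebesgue point of $\psi_\kappa(\theta)$ and of the tangent plane. Use normal coordinates at $z$, let $p$ project onto $T_z\Sigma$, and take $V=B_r(z)$. Then (6.1) gives

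$$
\liminf_{r\to0}\frac{\mu(\overline B_r(z))}{\mathcal H^m(\Sigma\cap\overline B_r(z))}\ge\psi_\kappa(\theta(z)).
$$

By differentiation of measures, $\mu\ge\psi_\kappa(\theta)\mathcal H^m\llcorner\Sigma$.

### The integral homology class

Let $L'$ be a Hermitian line bundle with $c_1(L')$ dual to $[S]$. We show that $L'\cong L$.

For closed $\omega$ we have $S(\omega)=\lim T_k(\omega)=\frac1{2\pi}\int F_0\wedge\omega$. So the real Chern classes agree, and $L'$ has a reference connection with curvature $F_0$. By Lemma 4 and (5.1), there are unit sections $w_k\in W^{1,1}(M,L')$ with $T(w_k,0)\to S$ in flat norm. Put

$$
\alpha_k=A_k+j(u_k,A_k)-j(w_k,0)\in L^1 .
$$

The current dual to $d\alpha_k$ is $2\pi(T_k-T(w_k,0))$, whose flat norm tends to zero.

By Hahn–Banach, the $L^1$ distance from $\alpha_k$ to the smooth closed 1-forms is $\sup_\beta\int\alpha_k\wedge\beta$. The supremum is over $(n-1)$-forms with $|\beta|\le1$ that annihilate all closed 1-forms. By $L^q$ Hodge theory, each such $\beta$ equals $d\omega$ with $\|\omega\|_\infty\le C$. Mollifying $\omega$ bounds the supremum by $C\,\mathbb F(T_k-T(w_k,0))$. So there are smooth closed forms $z_k$ with $\|\alpha_k-z_k\|_{L^1}\to0$.

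Harmonic 1-forms with periods in $2\pi\mathbb Z$ form a full lattice. We can therefore write $z_k=h_k-ig_k^{-1}dg_k$, with $g_k:M\to S^1$ smooth and $h_k$ harmonic and uniformly bounded.

Let $D$ be the product connection on $L\otimes\overline{L'}$, and put $s_k=\tilde u_k\otimes\bar w_k$. Then $|s_k|\le1$ and $|s_k|\to1$ in $L^1$. By (2.3),

$$
\|(D-i\alpha_k)s_k\|_{L^1}=\|D_{A_k}\tilde u_k-i\,j(u_k,A_k)\tilde u_k\|_{L^1}\le C\varepsilon_k\Lambda_k\to0 .
$$

Consequently $(D-ih_k)(\bar g_ks_k)\to0$ in $L^1$, and $\bar g_ks_k$ is bounded in $W^{1,1}$. Along a subsequence, $h_k\to h$ and $\bar g_ks_k\to s$ in $L^1$, where $|s|=1$ and $(D-ih)s=0$.

A weakly parallel section of a smooth connection is smooth. Thus $L\otimes\overline{L'}$ is trivial, and $S\in\mathcal C$. ∎

## 7. The upper bound: proof of Theorem A(iii)

By (ii), only the limsup inequality is needed. By Lemma 4, smoothing and a diagonal argument, it suffices to prove the following. For polyhedral $P\in\mathcal C$ and $\eta>0$, there are pairs with $u_k$ Lipschitz, $|u_k|\le1$ and $A_k,dA_k\in L^\infty$, such that

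$$
\mathbb F(T_k-P)\to0,\qquad\limsup_k\mathcal G_k(u_k,A_k)\le\mathbb M_\kappa(P)+C\eta,\tag{7.1}
$$

where $C$ is independent of $\eta$. We drop the index $k$ from $\varepsilon,\lambda,\Lambda$.

### Planar profiles

Fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $[0,\frac12]$ and $\chi=1$ on $[1,\infty)$. We define a length $\ell$, a modulus profile $f$ and a majorant $H$.

If $\kappa>0$, put

$$
\ell=\lambda\Lambda^{-1/4},\qquad f(r)=\chi(r/\varepsilon),\qquad
H(r)=\frac{\mathbf 1_{r\le\max(\varepsilon,\ell)}}{\max(r,\varepsilon)^2}+\frac{\lambda^2}{\ell^4}\mathbf 1_{r\le\ell}.
$$

If $\kappa=0$, put $\ell=\lambda/\Lambda$, so that $\log(\varepsilon\Lambda/\ell)=(1+o(1))/\Lambda$, and put

$$
f(r)=\min\Big\{1,\frac{\log_+(r/\ell)}{\log(\varepsilon\Lambda/\ell)}\Big\},\qquad
H(r)=\Big(\frac{\Lambda^2}{\max(r,\ell)^2}+\frac1{\varepsilon^2}\Big)\mathbf 1_{r\le\varepsilon\Lambda}+\frac{\lambda^2}{\ell^4}\mathbf 1_{r\le\ell}.
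$$

In both cases put $a(r)=\chi(r/\ell)$. Then $\ell\to0$, the function $H$ is nonincreasing, and direct computation gives

$$
f'^2+\frac{f^2(1-a)^2}{r^2}+\frac{(1-f^2)^2}{\varepsilon^2}+\frac{\lambda^2}{\ell^4}\mathbf 1_{r\le\ell}\le CH,\qquad
\int_0^\infty H\,r\,dr\le C\Lambda.\tag{7.2}
$$

The next lemma joins this crude profile to an almost optimal one.

**Lemma 5.** *Fix $N\in\mathbb Z$ and $\eta>0$. For large $k$ there are radii $r_k\to0$ and planar pairs $(U_t,\mathcal A_t)$, $0\le t\le1$, Lipschitz in $(t,x)$ and with $|U_t|\le1$, satisfying the following uniformly in $t$.*

(a) *$(U_0,\mathcal A_0)=(fe^{iN\vartheta},aN\,d\vartheta)$, and $(U_t,\mathcal A_t)=(e^{iN\vartheta},N\,d\vartheta)$ for $|x|\ge r_k$.*

(b) *$\int e_k(U_t,\mathcal A_t)\le C_{N,\eta}\Lambda$, and $\limsup_k\Lambda^{-1}\int e_k(U_1,\mathcal A_1)\le\psi_\kappa(N)+\eta$.*

(c) *$\int(|\partial_tU_t|^2+\lambda^2|\partial_t\mathcal A_t|^2)=o(\Lambda)$, and $\int_{B_{r_k}}(|\nabla U_t|+|\partial_tU_t|+|\mathcal A_t|)\to0$.*

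*Proof.* By conjugation assume $N\ge0$. If $N=0$, take $U_t=(1-t)f+t$ and $\mathcal A_t=0$, and use (7.2). Now let $N>0$.

*Case $\kappa=0$.* Take the constant path. Since $f(1-a)=0$, the gradient energy is $\pi/\log(\varepsilon\Lambda/\ell)=(\pi+o(1))\Lambda$. The magnetic and potential energies are $O(\Lambda^2)$. Finally $|\nabla U_0|+|\mathcal A_0|\le C/|x|$, which gives (c).

*Case $0<\kappa<\infty$.* Fix a pair in $\mathcal V_N$ with $|u|\le1$ and $E_\kappa\le\psi_\kappa(N)+\eta$. Let $(U_1,\mathcal A_1)$ be its pullback by $x\mapsto x/\lambda$, and interpolate linearly. In the variable $x/\lambda$, these pairs are uniformly bounded in $C^1$ and agree outside a fixed disc. Since $\kappa_k\to\kappa$ and $\lambda\to0$, all the claims follow.

*Case $\kappa=\infty$.* Choose distinct points $z_1,\dots,z_N\in B_{1/8}\subset\mathbb C$. On $B_{1/4}$ put

$$
W_t(x)=\prod_{l=1}^N\frac{x-tz_l}{|x-tz_l|}.
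$$

For $|x|\ge\frac14$ this product equals $e^{i(N\vartheta+\omega_t)}$, where $\omega_t=\sum_l\arg(1-tz_l/x)$ is smooth and single-valued. There we put $W_t=e^{i(N\vartheta+(1-\chi(2|x|))\omega_t)}$ instead. Set

$$
\delta_t(x)=\min_l|x-t\ell z_l|,\qquad U_t(x)=f(\delta_t(x))\,W_t(x/\ell),\qquad\mathcal A_t=\mathcal A_0,\qquad r_k=\ell .
$$

We have $\varepsilon/\ell\to0$. On $B_\ell$,

$$
|\nabla U_t|+\ell^{-1}|\partial_tU_t|\le\frac C{\max(\delta_t,\varepsilon)},\qquad|\mathcal A_0|+\ell|d\mathcal A_0|\le\frac C\ell .
$$

These bounds give (c) and the first part of (b). Near $z_l$ we have $|\nabla W_1|\le|x-z_l|^{-1}+C$. So the energy at $t=1$ is at most $\pi N\log(\ell/\varepsilon)+O(\Lambda^{1/2})=(\pi N+o(1))\Lambda$. ∎

### The construction on $M$

Take $K$ and $w$ from (5.1), and put $\delta=\operatorname{dist}(\cdot,K)$. Write $P=\sum_\sigma N_\sigma[\sigma]$, summing over all $m$-simplices of $K$, including those with $N_\sigma=0$. Choose smaller closed simplices $\sigma'\subset\operatorname{int}\sigma$ so that

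$$
K'=K\setminus\bigcup_\sigma\operatorname{int}\sigma'
$$

satisfies $\mathcal H^m(K')<\eta$. For all small $r$,

$$
\operatorname{vol}\{\operatorname{dist}(\cdot,K')<r\}\le C\eta r^2.\tag{7.3}
$$

**Step 1: a normal form near each $\sigma'$.** On a thin tube around a slightly larger simplex, trivialise $L$ and take oriented Fermi coordinates $(x,y)\in\mathbb R^2\times\sigma$. Then $|x|=\delta$. The tubes can be taken disjoint. Changing the reference connection, we may assume that $D_0=d$ near $\sigma'$.

Since $T(w,0)=P$, on the tube we have $w=e^{i(N_\sigma\vartheta+\varphi)}$ with $\varphi$ single-valued. If the tube is thin enough, $|\nabla\varphi|\le C_1/|x|$, where $C_1$ depends only on $C_0$ and $P$. Thus $\varphi=O(|\log|x||)$ and $\varphi\in W^{1,1}$.

Replace $w$ by $e^{-i\zeta\varphi}w$, where $\zeta$ is a cutoff supported in the tube and equal to 1 near $\sigma'$. This preserves $T(w,0)$. Now $w=e^{iN_\sigma\vartheta}$ and $D_0=d$ on a tube $\mathcal N_\sigma=B_{r_0}\times\sigma'$.

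The extra term $\varphi\,d\zeta$ is $o(1/\delta)$. So for all sufficiently small $\delta$ we still have $|D_0w|\le C_2/\delta$, with $C_2$ independent of $\eta$.

**Step 2: a crude global pair.** Put $v=j(w,0)$. Off $K$ we have $D_0w=ivw$ and $dv=-F_0$. The pair $(u,A)=(f(\delta)w,\,a(\delta)v)$ satisfies

$$
D_Au=\big(df+if(1-a)v\big)w,\qquad F_A=(1-a)F_0+da\wedge v .
$$

By (7.2), $e_k(u,A)\le CH(\delta)$ for large $k$. Near $K$ and outside the tubes $\mathcal N_\sigma$, we have $\delta=\operatorname{dist}(\cdot,K')$. Since $H$ is nonincreasing, (7.2) and (7.3) bound the energy outside the tubes by $C\eta\Lambda$.

**Step 3: inserting the optimal profiles.** In $\mathcal N_\sigma$ the crude pair is $(U_0(x),\mathcal A_0(x))$ from Lemma 5, with $N=N_\sigma$. Choose $t\in C_c^\infty(\operatorname{int}\sigma';[0,1])$ and replace it by $(U_{t(y)}(x),\mathcal A_{t(y)}(x))$. For large $k$ nothing changes near $\partial\mathcal N_\sigma$. This defines $(u_k,A_k)$.

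On $\{|x|\le r_k\}$ the metric is within a factor $1+o(1)$ of the product metric. In the product metric, the energy density is the planar one plus

$$
\tfrac12|\nabla t|^2\big(|\partial_tU_t|^2+\lambda^2|\partial_t\mathcal A_t|^2\big).
$$

Lemma 5 therefore gives

$$
\limsup_k\Lambda^{-1}\int_{\mathcal N_\sigma}e_k\le(\psi_\kappa(N_\sigma)+\eta)\mathcal H^m(\sigma)+C_{N_\sigma,\eta}\mathcal H^m(\sigma'\cap\{t<1\}).
$$

Choose $t$, independently of $k$, so that the last term is less than $\eta$. This proves the energy bound in (7.1).

Finally,

$$
2\big(J(u_k,A_k)-J(w,0)\big)=d\big(j(u_k,A_k)+A_k-v\big).
$$

The 1-form on the right is supported in a shrinking neighbourhood of $K$. It tends to zero in $L^1$, by Lemma 5(c) in the tubes and by $|v|\le C/\delta$ elsewhere. Hence $\mathbb F(T_k-P)\to0$. ∎

## 8. Type I vortices: proof of Theorem B

The first assertion of the theorem is (3.2). For the rest, we symmetrise along the level sets of $|u|$. This produces a radial energy containing a weight $s\ge1$, which records the isoperimetric defect. We then show that the optimal weight is $s=1$. That step extends the inequality $f'>fq/r$ of [GS] to the weighted problem.

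For locally absolutely continuous $f,q$ on $(0,\infty)$, write $v=q/r$ and $b=-q'/r$. For a measurable function $s>0$, put

$$
I(f,q,s)=\pi\int_0^\infty\Big(sf'^2+\frac{f^2v^2}s+b^2+\frac{\kappa^2}2(1-f^2)^2\Big)r\,dr .
$$

For $1\le R<\infty$, define

$$
I_R(N)=\inf\{I(f,q,s):\ q(0+)=N,\ 1\le s\le R\}.
$$

Replacing $f$ by $\min(|f|,1)$ and $q$ by $\min(|q|,N)$ does not increase $I$. By Cauchy–Schwarz, a bound on $I$ gives $|q(r)-N|\le Cr$.

### Step 1: $\psi_\kappa(N)\le I_1(N)$

Let $I(f,q,1)<\infty$, with $0\le f\le1$ and $0\le q\le N$. The pair $(u,A)=(fe^{iN\vartheta},(N-q)\,d\vartheta)$ has $u\in W^{1,2}_{\rm loc}$, $A\in L^\infty$ and $dA=b\,dx$. Its energy is $I(f,q,1)$.

Both $1-f$ and $v=fv+(1-f)q/r$ lie in $L^2((1,\infty),r\,dr)$. Multiply $1-f$ and $q$ by $1-\chi(r/r_0)$, with $\chi$ as in Section 7. The energy changes by $o(1)$ as $r_0\to\infty$. Smoothing then gives competitors in $\mathcal V_N$.

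### Step 2: $\inf_RI_R(N)\le\psi_\kappa(N)$

Let $(u,A)\in\mathcal V_N$ equal $(e^{iN\vartheta},N\,d\vartheta)$ outside $B_{r_0}$, and assume $\rho:=|u|\le1$. Write $dA=F\,dx$.

Let $f(|x|)$ be the radially nondecreasing rearrangement of $\rho$ on $B_{r_0}$. It is Lipschitz and $f(r_0)=1$. Also $f(0)=0$, because $u$ has nonzero degree and so has a zero.

Order the points of $B_{r_0}$ by the value of $\rho$, breaking ties by the first coordinate. Let $\pi\mathsf r(x)^2$ be the area of the set of points preceding $x$. Then $|\{\mathsf r<r\}|=\pi r^2$ for $0\le r\le r_0$, and $\rho=f\circ\mathsf r$ almost everywhere. Put

$$
Q(r)=\frac1{2\pi}\int_{\{\mathsf r>r\}}F\,dx,\qquad q=|Q|,
$$

and extend by $f=1$, $q=0$ for $r\ge r_0$. Then $q(0)=N$.

The function $-Q'/r$ is the conditional expectation of $F$ given $\mathsf r$. Jensen's inequality and equimeasurability give

$$
\pi\int\Big(b^2+\frac{\kappa^2}2(1-f^2)^2\Big)r\,dr\le\int\Big(\frac{F^2}2+\frac{\kappa^2}4(1-\rho^2)^2\Big)dx.\tag{8.1}
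$$

Let $\mathcal R\subset(0,1)$ be the set of regular values of $\rho$. It is open, and has full measure by Sard's theorem. For $t\in\mathcal R$ put

$$
\alpha(t)=|\{\rho<t\}|,\qquad p(t)=\int_{\{\rho=t\}}|\nabla\rho|\,d\mathcal H^1 .
$$

Then $\alpha'(t)=\int_{\{\rho=t\}}|\nabla\rho|^{-1}d\mathcal H^1>0$. On $O=f^{-1}(\mathcal R)$ we have $\alpha(f(r))=\pi r^2$. So $f'(r)=2\pi r/\alpha'(t)$, where $t=f(r)$. Off $O$, $f'=0$ almost everywhere.

By Cauchy–Schwarz and the isoperimetric inequality,

$$
p(t)\alpha'(t)\ge\mathcal H^1(\{\rho=t\})^2\ge4\pi\alpha(t)=(2\pi r)^2 .
$$

Therefore

$$
s(r):=\frac{p(f(r))}{2\pi rf'(r)}\ge1\qquad\text{on }O.
$$

On $\{\rho>0\}$ put $\xi=j(u,A)/\rho^2$. Then $|D_Au|^2=|\nabla\rho|^2+\rho^2|\xi|^2$ and $d\xi=-F\,dx$. Also $\xi=0$ outside $B_{r_0}$. Stokes' theorem on $\{\rho>t\}$ and Cauchy–Schwarz give

$$
(2\pi q(r))^2\le\Big(\int_{\{\rho=t\}}|\xi|\Big)^2\le p(t)\int_{\{\rho=t\}}\frac{|\xi|^2}{|\nabla\rho|}.
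$$

By the coarea formula and the substitution $t=f(r)$,

$$
\frac12\int|D_Au|^2\ge\frac12\int_{\mathcal R}\Big(p+\frac{t^2(2\pi q)^2}p\Big)dt=\pi\int_O\Big(sf'^2+\frac{f^2v^2}s\Big)r\,dr.\tag{8.2}
$$

Put $s_R=\min(s,R)$ on $O$ and $s_R=R$ elsewhere. Adding (8.1) and (8.2) gives

$$
I_R(N)\le I(f,q,s_R)\le E_\kappa(u,A)+\frac\pi R\int_0^{r_0}f^2v^2\,r\,dr .
$$

The last integral is finite, since $f\le Cr$ and $q$ is bounded. Let $R\to\infty$.

### Step 3: $I_R(N)=I_1(N)$ for every $R$, and the infimum is attained

The function

$$
\Psi(x,y)=\min_{1\le s\le R}(sx^2+y^2/s)
$$

is continuous, even in $x$, and at least $x^2+y^2/R$. For $x\ge0$,

$$
\tfrac12\partial_x\Psi=\max\{x,\min(Rx,|y|)\}.
$$

So $\Psi$ is convex in $x$.

Take a minimising sequence with $0\le f\le1$ and $0\le q\le N$. It is bounded in $W^{1,2}_{\rm loc}(0,\infty)$, and satisfies $|q-N|\le Cr$ uniformly. The direct method gives a minimiser $(f,q,s)$ with the same bounds. We may take

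$$
s=\min\{R,\max\{1,fv/|f'|\}\}\ \text{ where }fv>0,\qquad s=1\ \text{ where }fv=0.\tag{8.3}
$$

With $s$ held fixed, $(f,q)$ minimises $I(\cdot,\cdot,s)$ subject only to $q(0+)=N$. Hence, weakly on $(0,\infty)$,

$$
(rsf')'=r\Big(\frac{fv^2}s-\kappa^2f(1-f^2)\Big),\qquad b'=-\frac{f^2v}s.\tag{8.4}
$$

Define

$$
Z=sf'-fv,\qquad\zeta=b-\kappa^2(1-f^2).
$$

Both lie in $L^2(r\,dr)$. By (8.4) they are locally Lipschitz and satisfy

$$
(rZ)'+\frac vs\,rZ=rf\zeta,\qquad
\zeta'=\frac fs\big(2\kappa^2Z-(1-2\kappa^2)fv\big).\tag{8.5}
$$

Put $Y=rZ\exp\int_1^r(v/s)$. Then $Y$ is $C^1$, with $Y'=rf\zeta\exp\int_1^r(v/s)$.

*Claim 1: $Z\ge0$.* Suppose $Z(r_*)<0$, and let $(r_-,r_+)$ be the component of $\{Z<0\}$ containing $r_*$. Since $2\kappa^2<1$, (8.5) shows that $\zeta$ is nonincreasing on this interval.

- If $\zeta(r_*)<0$, then $Y$ is nonincreasing on $[r_*,r_+)$. So $r_+=\infty$, and $\zeta\le\zeta(r_*)<0$ on $[r_*,\infty)$. This contradicts $\zeta\in L^2(r\,dr)$.
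- If $\zeta(r_*)\ge0$, then $(rZ)'\ge0$ on $(r_-,r_*]$. So $rZ\le r_*Z(r_*)<0$ there, and $r_-=0$. This contradicts $Z\in L^2(r\,dr)$.

*Claim 2: $Z>0$ wherever $fv>0$.* Suppose $Z(r_*)=0$ at such a point. Then $Y$ has a minimum at $r_*$, so $\zeta(r_*)=0$. By (8.5), $\zeta'<0$ almost everywhere near $r_*$. Hence $Y<0$ just to the right of $r_*$, contradicting Claim 1.

Where $s>1$, (8.3) gives $fv>0$ and $s|f'|\le fv$, so $Z\le0$. By Claim 2 this set is null. Thus $s=1$ almost everywhere, and $I_R(N)=I(f,q,1)=I_1(N)$.

Steps 1–3 show that

$$
\psi_\kappa(N)=I_R(N)=I(f,q,1)\qquad\text{for every }R\ge1.\tag{8.6}
$$

With $s=1$, equations (8.4) are the radial Ginzburg–Landau equations. This proves the minimality of the radial vortex.

### Step 4: strict monotonicity

Let $(f,q)$ be the minimiser of degree $N$. Then $fv\not\equiv0$. Otherwise (8.4) and $b\in L^2(r\,dr)$ would give $b\equiv0$, hence $q\equiv N$ and $f\equiv0$, which has infinite energy. For constant weights $s$, Claims 1 and 2 now give

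$$
\frac{d}{ds}\Big|_{s=1}I(f,q,s)=\pi\int_0^\infty Z\,(Z+2fv)\,r\,dr>0 .
$$

Let $N'>N$ and $c=N'/N$. Choose a constant $s\in(1/c,1)$ with $I(f,q,s)<\psi_\kappa(N)$. Put

$$
\hat f(r)=f(r/\sqrt c),\qquad\hat q(r)=c\,q(r/\sqrt c).
$$

Then $\hat q(0+)=N'$ and $1\le cs\le c$. By (8.6) in degree $N'$ and a change of variables,

$$
\psi_\kappa(N')\le I(\hat f,\hat q,cs)=c\,I(f,q,s)<\frac{N'}N\,\psi_\kappa(N).\qquad\blacksquare
$$

## 9. Proof of Corollary C

The class $\mathcal C$ is nonempty, so (iii) gives $\limsup_k\inf\mathcal G_k\le\inf_{\mathcal C}\mathbb M_\kappa<\infty$. By (i) and (ii), every subsequence has a further subsequence with $T_k\to S\in\mathcal C$ and $\mu_k\rightharpoonup\mu\ge\psi_\kappa(\theta)\mathcal H^m\llcorner\Sigma$. Hence

$$
\inf_{\mathcal C}\mathbb M_\kappa\le\mathbb M_\kappa(S)\le\mu(M)\le\inf_{\mathcal C}\mathbb M_\kappa .
$$

Equality holds throughout, which proves the convergence statements.

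For the last assertion, take $M=\mathbb R^3/\mathbb Z^3$ and $c_1(L)$ dual to the primitive class $(2l,1,0)\in H_1(M;\mathbb Z)$. Calibration by the constant unit 1-form in this direction shows that the mass minimisers are the closed geodesics in this class, with multiplicity one. Their $\mathbb M_\kappa$-energy is $\psi_\kappa(1)\sqrt{4l^2+1}>2l\,\psi_\kappa(1)$.

Now take $l$ disjoint circles of multiplicity two in the first coordinate direction, and one circle of multiplicity one in the second. This cycle lies in the same class and has energy $l\,\psi_\kappa(2)+\psi_\kappa(1)$. By Theorem B, $\psi_\kappa(2)<2\psi_\kappa(1)$, so this energy is smaller for large $l$. For such $l$, no minimiser of $\mathbb M_\kappa$ minimises mass. ∎
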